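\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\mm}{\mathsf m}
\newcommand{\ee}{\mathsf e}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Persistence of infinite-gap tori of the defocusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a KAM theorem for the infinite dimensional invariant tori of the defocusing NLS
equation on the circle. Under a small perturbation of the nonlinearity, most of the tori whose
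actions decay like a fixed large power of the index persist. These tori have full dimension,
finite Sobolev regularity and arbitrary size. No external parameters are used.
\end{abstract}

\section{Introduction}
The subject of this paper is the equation
\begin{equation}\label{eq}
i\partial_tu=-\partial_x^2u+2|u|^2u+\varepsilon F'(|u|^2)u,\qquad x\in\R/\Z,
\end{equation}
where $F:\R\to\R$ is real analytic. Its Hamiltonian is $H=H_{\rm NLS}+\varepsilon P$ with
\[
H_{\rm NLS}=\int_0^1\big(|\partial_xu|^2+|u|^4\big)\,dx,\qquad P=\int_0^1F(|u|^2)\,dx .
\]
For $\varepsilon=0$ it is integrated by the spectral theory of the Zakharov--Shabat operator
\[
L(u)=i\begin{pmatrix}1&0\\0&-1\end{pmatrix}\partial_x+\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix}.
\]
Let $\av n=\max(1,|n|)$, let $h^j$ be the space of sequences with
$\sum_{n\in\Z}\av n^{2j}|z_n|^2<\infty$, and let $\mathcal Fu=(\hat u(n))_{n\in\Z}$. Up to a change
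of sign and of labelling, the following is known.
\begin{itemize}
\item[(B1)] (\cite{GK}, Theorems 17.2 and 20.2.) There is a real analytic symplectic diffeomorphism
$\Phi:L^2\to\ell^2$, the Birkhoff map, with $\Phi(0)=0$ and $d_0\Phi=\mathcal F$. It restricts to a
real analytic diffeomorphism $H^j\to h^j$ for each integer $j\ge1$. The actions $I_n=|z_n|^2$ depend
only on the periodic spectrum of $L(u)$, and $H_{\rm NLS}$ is a real analytic function of them.
\item[(B2)] (\cite{KST2}, based on the spectral asymptotics of \cite{KST1}.) For integers $j\geq1$ the
maps $\Phi-\mathcal F:H^j\to h^{j+1}$ and $\Phi^{-1}-\mathcal F^{-1}:h^j\to H^{j+1}$ are real analytic.
\item[(B3)] (\cite{KST3}.) With $\omega_n=\partial_{I_n}H_{\rm NLS}$, the map
$\tilde\omega=(\omega_n-4\pi^2n^2)_{n\in\Z}$ is real analytic from $h^1$ to $\ell^\infty$.
\end{itemize}
We normalize the phases of $\Phi$ as in Appendix A. By (B1) the phase space is a union of invariant tori
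\[
\T_\xi=\{z:\ |z_n|^2=\xi_n\ \ \forall n\in\Z\},
\]
on which the motion is $z_n(t)=e^{-it\omega_n(\xi)}z_n(0)$. The dimension of $\T_\xi$ is the number of
open gaps in the spectrum of $L(u)$, and typically all gaps are open. We ask whether these typical
tori survive when $\varepsilon\ne0$.

A \emph{box of order $s$} is a product $Q=\prod_{n\in\Z}Q_n$ of compact intervals such that, for some
constant $A_0>1$,
\[
Q_n\subseteq\big[A_0^{-1}\av n^{-2s},A_0\av n^{-2s}\big],\qquad |Q_n|\ge A_0^{-1}\av n^{-2s}.
\]
No smallness is assumed. We endow $Q$ with the product $\mathbb P$ of the normalized Lebesgue measures.

\begin{thm}\label{main}
There is an absolute constant $s_0$ with the following property. Let $Q$ be a box of order $s\ge s_0$,
let $F$ be real analytic, and let $0<\delta<1/2$. If $|\varepsilon|$ is sufficiently small, then there
is a Borel set $Q_\varepsilon\subseteq Q$ with $\mathbb P(Q_\varepsilon)\ge1-\delta$, and for each
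$\xi\in Q_\varepsilon$ there are a continuous injective map $\Theta:\T_\xi\to h^1$ and frequencies
$\omega^\varepsilon\in\R^\Z$, such that:
\begin{itemize}
\item[(i)] $|\Theta(z)_n-z_n|\le\delta|z_n|$ and $|\omega_n^\varepsilon-\omega_n(\xi)|\le\delta$ for all
$n\in\Z$ and $z\in\T_\xi$;
\item[(ii)] the numbers $\omega_n^\varepsilon$, $n\in\Z$, are rationally independent;
\item[(iii)] for every $z\in\T_\xi$,
\[
u(t)=\Phi^{-1}\circ\Theta\big((e^{-it\omega_n^\varepsilon}z_n)_{n\in\Z}\big),\qquad t\in\R,
\]
is a solution of \eqref{eq}.
\end{itemize}
\end{thm}

\begin{cor}\label{maincor}
Let $s\ge s_0$ be an integer. The solutions in Theorem \ref{main} are almost periodic in $H^{s-1}$, are
not quasi-periodic, and satisfy
\[
c|n|^{-s}\le|\hat u(t,n)|\le C|n|^{-s}\qquad\forall t\in\R,\ \forall|n|\ge n_0
\]
with positive constants $c,C,n_0$.
\end{cor}

\begin{rem}
The theorem applies, for instance, to the cubic--quintic equation. The probability refers to the actions
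which label the tori; we make no claim about a measure on the initial data of \eqref{eq}. The constant
$s_0$ is large and has not been optimized. The invariance of $P$ under translations and phase rotations
is used in an essential way.
\end{rem}

The usual KAM step excludes all small divisors up to a truncation order and pays for the truncation by a
loss of analyticity. For polynomially decaying actions these losses are not summable. Our proof avoids
truncation. We measure the harmonics of the perturbation in $\ell^p$ with a small fixed $p<1$, and leave
the nearly resonant ones in the remainder. If each harmonic is nearly resonant with conditional
probability $\vartheta$, then the part left over is typically smaller by a factor of about
$\vartheta^{1/p}$. This is enough for superlinear convergence, and $p$ never changes.

As the actions are the only parameters, the twist has to be controlled in all modes at once. For this
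purpose our norms also record the variation of the second derivatives along diagonals. The norms are
studied in Section \ref{sec:norms}, and the iteration is carried out in Section \ref{sec:proof}. The
required properties of the Birkhoff map and of the NLS frequencies are proved in Appendices A and B.

\medskip
\noindent{\em Related work:}
Finite-gap tori of arbitrary size are known to persist; see \cite{Ku}, \cite{KP} for KdV and \cite{BKM}
for NLS. For typical large solutions of perturbed KdV equations, the survey \cite{HK} describes results
on the time scale $\varepsilon^{-1}$ and asks for longer times. Stability for long finite times near
finite-gap tori is studied in \cite{KM}, \cite{BG}, \cite{Hu}.

For NLS equations with infinitely many external parameters, small almost periodic solutions were
constructed by P\"oschel \cite{Po}. Bourgain \cite{Bo3} obtained full dimensional tori with amplitudes
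$e^{-c\sqrt{|n|}}$ (see also \cite{BMP1}), and Cong \cite{Co} reached $e^{-c\log^a|n|}$, $a>2$. The
problem of polynomial decay, attributed to Kuksin, is left open in \cite{Bo3}. Solutions of finite
regularity supported on sparse sets of modes are found in \cite{BMP2}. Without external parameters,
infinite dimensional tori near the origin were constructed in \cite{BGR}. Two recent preprints address
neighbouring questions, namely Lagrangian tori of completely resonant NLS equations \cite{BP} and tori
with polynomial decay \cite{TL}; we use nothing from them. We know of no earlier theorem on the
persistence of most infinite-gap tori of arbitrary size, for any rate of decay.

Several ingredients have precedents. The iteration on shrinking domains of actions is Arnold's
\cite{Ar}. Fractional moments are familiar from localization theory \cite{AM}. The condition on
diagonals is a variant of the T\"oplitz--Lipschitz property of \cite{EK}. The arithmetic of resonances
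among at most four modes is used in \cite{KuP} and \cite{Bo3}, and the comparison of sextic terms with
the twist in \cite{Bo2} and \cite{BFG}. The residue computation in Appendix B follows the approach of
Krichever and of Bikbaev and Kuksin, see \cite{BK}.

\medskip
\noindent{\em Notation:}
We identify functions of $u$ with functions of $z=\Phi(u)$. On complex domains $z_n$ and
$z_{\bar n}=\bar z_n$ are independent variables, with derivatives $\partial_n$ and $\partial_{\bar n}$.
We put $\{f,g\}=-i\sum_n(\partial_nf\,\partial_{\bar n}g-\partial_{\bar n}f\,\partial_ng)$ and denote
the Hamiltonian vector field of $g$ by $V_g$. A \emph{rotation} is a map $z_n\mapsto e^{i\phi_n}z_n$.
The \emph{harmonic} of the monomial $\prod z_n^{a_n}\bar z_n^{b_n}$ is $\kappa=a-b$. Its momentum is
$\mm=\sum n\kappa_n$, its energy is $\ee=\sum n^2\kappa_n$, and $|\kappa|=\sum|\kappa_n|$. We write
$z^{[\kappa]}$ for the monomial of lowest degree with harmonic $\kappa$, and $\av f$ for the part of $f$
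with harmonic $0$. If $f=\av f$, then $f$ is called \emph{integrable}. Finally, $BV$ is the space of
sequences with norm $\sup|a_n|+\sum|a_{n+1}-a_n|$, and
\[
X_0=\C\oplus\ell^1\ \ \text{(constant plus summable sequences)},\qquad X_m=BV\quad(m\ne0).
\]

\section{Spaces of Hamiltonians}\label{sec:norms}
In this section we introduce the norms used in the iteration and prove their basic properties. Fix a box
$Q$ of order $s$ and put $p=1/200$. To a small number $r>0$ we attach
\[
\rho=r^2,\quad\theta=r^{0.001},\quad\eta=\rho\,\theta^{1.9},\quad
N=\lfloor(r\theta^{0.9})^{-1/s}\rfloor,\quad W=r^{-0.075},\quad M=W^{1/\beta}.
\]
Primes indicate the same quantities for $r'=\theta r$. Here $\beta\ge201$ is an absolute constant and
$s\ge s_0:=100\beta^2$, so that $(N')^{\beta+1/p+1}\le M$.

Constants $c,C$ may depend on $Q$, $F$ and $\beta$, but not on $r$. We write $a\lesssim b$ if
$a\le CM^{C'}b$ with an exponent $C'$ that is independent of $\beta$, $Q$ and $F$. Only finitely many
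such exponents occur. We fix $\beta$ so large that all the factors $CM^{C'}$ are less than
$\theta^{-0.01}$ for small $r$.

Call $n$ \emph{near} if $|n|\le N$ and \emph{far} otherwise. For near $n$ bisect $Q_n$ repeatedly until
the pieces have length at most $\rho/2$. A \emph{cell} $\cC$ of scale $r$ is a product of one such piece
for each near $n$ with the intervals $Q_n$ for far $n$. Cells of scale $r'$ refine those of scale $r$.
By the choice of $N$,
\begin{equation}\label{sides}
\text{the near sides of $\cC$ have length}\ \ge c\rho\theta^{1.8},\qquad
\xi_n\le C\rho\theta^{1.8}\ \text{ for far }n .
\end{equation}
Let $\zeta_n$ be the left endpoint of the $n$-th side for near $n$, and $\zeta_n=0$ for far $n$. Let
$\widehat\cC$ be the set obtained from $\cC$ by replacing the far sides by $[0,A_0\av n^{-2s}]$. Put
\[
J_n=z_n\bar z_n-\zeta_n,\quad R_n=(\zeta_n+\rho)^{1/2}\quad(n\text{ near}),\qquad
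w_n=\min(|n|,M)^\beta,\quad r_n=r/w_n\quad(n\text{ far}).
\]
Let $\A$ be the set of symbols $n,\bar n$ with $n$ far, and $w_{\bar n}=w_n$, $r_{\bar n}=r_n$. For
$\alpha\in\A^d$ let $z^\alpha=\prod z_{\alpha_j}$, $r^\alpha=\prod r_{\alpha_j}$ and
$w(\alpha)=\max w_{\alpha_j}$. All three equal $1$ if $d=0$. We consider series
\begin{equation}\label{series}
f=\sum_{k,l}\sum_{d\ge0}\frac1{d!}\sum_{\alpha\in\A^d}f_{kl}(\alpha)\,z^{[k]}J^lz^\alpha,
\qquad k\in\Z^{2N+1},\ l\in\Z_{\ge0}^{2N+1},
\end{equation}
with coefficients symmetric in $\alpha$, in which \emph{only harmonics with $\sum\kappa_n=0$ and
$\sum n\kappa_n=0$ occur}. We call $k$ the near harmonic, $d$ the far degree, and $|k|+|l|+d$ the degree
of a term.

For $\alpha\in\A^{d-2}$ and $m\in\Z$, the sequence $n\mapsto f_{kl}(n,\overline{n+m},\alpha)$ is called
an \emph{$m$-diagonal}. The sequences $n\mapsto f_{kl}(n,m-n,\alpha)$ and
$n\mapsto f_{kl}(\bar n,\overline{m-n},\alpha)$ are called \emph{antidiagonals}. An entry is $0$ if one
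of its first two symbols is not far. Let $|f|_{kld}$ be the least constant such that
\begin{align}
r^\alpha w(\alpha)^2\,|f_{kl}(\alpha)|&\le|f|_{kld}\qquad\forall\alpha\in\A^d,\label{nA}\\
\rho\,r^\alpha\,\big\|\big(f_{kl}(n,\overline{n+m},\alpha)\big)_n\big\|_{X_m}&\le|f|_{kld}
\qquad\forall\alpha\in\A^{d-2},\ m\in\Z .\label{nB}
\end{align}
For $0<\sigma\le1$ define
\[
\|f\|_\sigma^p=\sum_k\Big(\sum_{l,d}e^{\sigma(|k|+|l|+d)}\prod_nR_n^{|k_n|}\ \rho^{|l|}\,
\frac{|f|_{kld}}{d!}\Big)^p .
\]
Then $\|f+g\|_\sigma^p\le\|f\|_\sigma^p+\|g\|_\sigma^p$, and the ordinary triangle inequality holds for
series with one fixed $k$. As $r_aw_a=r$, \eqref{nA} implies
\begin{equation}\label{nC}
r\,r^\alpha|f_{kl}(a,\alpha)|\le|f|_{kld},\qquad \rho\,r^\alpha|f_{kl}(a,b,\alpha)|\le|f|_{kld}
\qquad(a,b\in\A).
\end{equation}

Generating functions are measured by a stronger quantity $\|\cdot\|_\sigma^\sharp$. It is defined in the
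same way, with two changes. The bound \eqref{nB} is also required for the $\ell^1$ norms of the
antidiagonals, and for $m\ne0$ the norm of $X_m$ is replaced by
\[
\|a\|_{X_m^\sharp}=\inf\{\|a'\|_{\ell^1}+|m|\,\|a''\|_{BV}:\ a=a'+a''\}.
\]
Multiplication by elements of $BV$ is bounded on $X_m^\sharp$, and
\begin{equation}\label{shift}
\|a-a(\cdot\pm m)\|_{\ell^1}\le2\|a\|_{X_m^\sharp}.
\end{equation}

\begin{lem}\label{bracket}
For $\tau_1,\tau_2>0$ one has
$\|\{f,\chi\}\|_\sigma\le C(\rho\tau_1\tau_2)^{-1}\|f\|_{\sigma+\tau_1}\|\chi\|^\sharp_{\sigma+\tau_2}$.
\end{lem}
\begin{proof}
Near harmonics add under brackets, and $\ell^p$ is a convolution algebra. It is therefore enough to take
$f$ and $\chi$ with one value of $(k,l,d)$ each, and to prove the bound with $\sigma$ on both sides and
with the product of the degrees in place of $(\tau_1\tau_2)^{-1}$.

For near $n$, give $z_n,\bar z_n$ the weight $e^\sigma R_n$ and $J_n$ the weight $e^\sigma\rho$. The
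substitution $z_n\bar z_n=\zeta_n+J_n$ does not increase weights. The brackets
$\{z_n,\bar z_n\}=-i$, $\{z_n,J_n\}=-iz_n$ and $\{\bar z_n,J_n\}=i\bar z_n$ cost at most a factor
$\rho^{-1}$. By the Leibniz rule this accounts for the near variables.

The coefficient of $\{f,\chi\}$ at $\alpha$ is a sum over the splittings of $\alpha$ into subtuples
$\alpha_1,\alpha_2$. Each splitting contributes a bracket in the near variables, with coefficient
$f(\alpha_1)\chi(\alpha_2)$, and contractions $\pm if(a,\alpha_1)\chi(\bar a,\alpha_2)$ with $a\in\A$.
By conservation of momentum at most two symbols $a$ contribute. The number of splittings is absorbed by
the factorials, up to the product of the far degrees. The bound \eqref{nA} now follows from
$w(\alpha)\le w(\alpha_1)w(\alpha_2)$ and
\[
\rho\,w(\alpha)^2\le r_a^2\,w(a,\alpha_1)^2\,w(\bar a,\alpha_2)^2 .
\]
For \eqref{nB}, fix the splitting of $\alpha$ and distinguish the positions of the two running symbols
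$n$ and $\overline{n+m}$.

(a) Both belong to the same factor. Then the contracted symbol, if any, is determined by the other factor
and does not depend on $n$. We get a constant multiple of an $m$-diagonal, and use \eqref{nB},
\eqref{nA} and $r_a^2w_a^2=\rho$.

(b) They belong to different factors and the bracket is taken in the near variables. Then only one value
of $n$ contributes, and \eqref{nC} applies.

(c) They belong to different factors and the contraction is a product of two antidiagonals. That of $f$
is bounded by \eqref{nC} and that of $\chi$ is in $\ell^1$.

(d) They belong to different factors and the contraction is a product of two diagonals. This product is
in $BV$, which suffices for $m\ne0$. For $m=0$ the two terms of this type add up to
$i\big(G(n)-G(n-j)\big)$, where
\[
G(n)=f(n,\overline{n+j},\alpha_1)\,\chi(n+j,\bar n,\alpha_2)
\]
and $j$ is fixed by conservation of momentum. The sum vanishes if $j=0$. Otherwise $G\in X_j^\sharp$, and
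\eqref{shift} gives the required $\ell^1$ bound.
\end{proof}

\begin{lem}\label{homol}
(i) One has $\|\av f\|_\sigma\le C\|f\|_\sigma$.

(ii) Let $\omega\in\R^\Z$ satisfy $|\omega_n-4\pi^2n^2|\le C$, and assume that
$|\kappa\cdot\omega|\ge\eta$ for all harmonics of $f$. Then the termwise solution $\chi$ of
$\{\chi,\omega\cdot I\}=f$ satisfies $\|\chi\|^\sharp_\sigma\le C\eta^{-1}\|f\|_\sigma$.
\end{lem}
\begin{proof}
The harmonic is constant along a $0$-diagonal, and it vanishes at most once along any other diagonal.
This proves (i).

In (ii) the coefficients are multiplied by $i/(\kappa\cdot\omega)$, which takes care of \eqref{nA} and
of the $0$-diagonals. Along an $m$-diagonal with $m\neq0$ we have $\kappa\cdot\omega=-8\pi^2m(n-x)+O(1)$
for some $x\in\R$. Let
\begin{equation}\label{bdef}
b(y)=1/y\quad(|y|>1),\qquad b(y)=0\quad(|y|\le1).
\end{equation}
The sequence $b(n-x)$ is bounded in $BV\cap\ell^2$, uniformly in $x$. On the support of the diagonal,
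$1/(\kappa\cdot\omega)$ differs from $-b(n-x)/(8\pi^2m)$ by a sequence of $\ell^1$ norm at most $C/\eta$.
This gives the bound in $X_m^\sharp$. Along an antidiagonal,
$\kappa\cdot\omega=\pm8\pi^2(n-x_1)(n-x_2)+O(1)$ with $x_1,x_2\in\C$. We bound $O(1)$ of the reciprocals
by $1/\eta$, sum the others by the Cauchy--Schwarz inequality, and use \eqref{nC}.
\end{proof}

A series on $\cC$ can be expanded anew on a cell $\cC'\subseteq\cC$ of scale $r'$. This preserves the
harmonics $\kappa$. We denote the new norm by $\|\cdot\|'_\sigma$. For integrable $g$ we write
\[
g^{(2)}=g-g(\zeta)-\nabla g(\zeta)\cdot(I-\zeta),
\]
where $\nabla$ is the gradient in the actions and $\zeta$ belongs to the cell on which the norm is taken.

\begin{lem}\label{restrict}
(i) One has $\|f\|'_\sigma\lesssim\theta^{-0.15}\|f\|_\sigma$. If all terms of $f$ have far degree
$d\ge5$, then $\|f\|'_\sigma\lesssim\theta^{4.35}\|f\|_\sigma$.

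(ii) Let $f^{\rm far}$ consist of the terms of $f$ with $d=4$ whose four far indices all have modulus
at least $M'$. Then $\|f^{\rm far}\|'_\sigma\lesssim\theta^{4.15}\|f\|_\sigma$.

(iii) If $g$ is integrable, then $\|g^{(2)}\|'_\sigma\lesssim\theta^4\|g^{(2)}\|_\sigma$.
\end{lem}
\begin{proof}
(i) For $|n|\le N$ we have $0\le\zeta'_n-\zeta_n\le\rho/2$. So $R'_n\le R_n$, and the substitution
$J_n=J'_n+\zeta_n'-\zeta_n$ does not increase weights. Fix $k$ and $d$. Split each $\alpha\in\A^d$ into
the tuple $\gamma$ of symbols with $N<|n|\le N'$ and the rest $\alpha'$. For fixed $\gamma$ the
corresponding terms have a single new near harmonic. By \eqref{sides}, each symbol of $\gamma$ changes
the weight by a factor at most $R'_n/r_n\le C\theta^{0.9}(N')^\beta$. Each symbol of $\alpha'$ changes it
by $r'_n/r_n\le\theta$, and $w'(\alpha')^2\le\theta^{-0.15}w(\alpha)^2$. A new diagonal is an old one
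with $O(N')$ entries replaced by $0$, which costs a factor $CN'$. There are at most $(4N')^j$ tuples
$\gamma$ of length $j$, and at most $2^d$ ways of placing them. Summing over $\gamma$ in $\ell^p$, we
find that the norm of the part with given $k,d$ is multiplied by at most
\[
CN'\theta^{-0.15}(CM\theta^{0.9})^d .
\]
It remains to sum over $d$ and $k$.

(ii) For $|n|\ge M'$ we have $w'_n/w_n=\theta^{-0.075}$. The weights in both \eqref{nA} and \eqref{nB}
are thus multiplied by $\theta^{4.15}$. Cutting the diagonals costs a factor $CM'$.

(iii) Expand $g^{(2)}$ first at $\zeta'$, with $N'$ and $w'$ but with the radius $r''=rM^{-3}$ in place
of $r'$. Only the near harmonic $0$ occurs, so the sum over $\gamma$ is taken in $\ell^1$, and
$\sum_{N<|n|\le N'}R''_n/r_n\le C/M$. The largest index in $\alpha'$ occurs at least twice, so the factor
$\theta^{-0.15}$ is absent. Hence this norm is $\lesssim\|g^{(2)}\|_\sigma$. Passing from $r''$ to $r'$
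multiplies the weight of each term with $2|l|+d\ge4$ by at most $(\theta M^3)^4$.
\end{proof}

Next we regard the series as functions. Let $D(\sigma)$ be the open subset of the complexified space
$\ell^1$ given by
\[
|z_n|,|\bar z_n|<e^\sigma R_n,\quad|J_n|<e^\sigma\rho\quad(n\text{ near}),\qquad
\sum_{a\in\A}|z_a|/r_a<e^\sigma .
\]
On it \eqref{series} converges absolutely and $|f|\le\|f\|_\sigma$. For $I\in\widehat\cC$ the sum of
$\sqrt{I_n}/r_n$ over far $n$ is at most $CM\theta^{0.9}$. Hence $D(\sigma)$ contains the $\ell^1$ ball
of radius $c\sigma\rho$ around each point of $\T_\xi$, $\xi\in\cC$. The inequalities in the last proof
also give $D'(\sigma)\subseteq D(\sigma)$. Let $E$ be the space with norm
$\|z\|_E=\sup_n\av n^s(|z_n|+|\bar z_n|)$.

\begin{lem}\label{fields}
Let $0<\tau<\sigma$ and $\tau^{-s-4}\le M$.

(i) On $D(\sigma-\tau)$ the quantities $|(V_f)_n|/R_n$, $|(V_f)_{\bar n}|/R_n$ and $|\{J_n,f\}|/\rho$
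for near $n$, as well as $\sum_{a\in\A}|(V_f)_a|/r_a$, are $\lesssim\|f\|_\sigma/\rho$.

(ii) On $D(\sigma-\tau)\cap E$ one has
$\|V_f(z)\|_E\lesssim\theta^{-1}W\rho^{-1}\|f\|_\sigma(1+\|z\|_E)$.

(iii) If $g$ is integrable, then on $\widehat\cC$
\[
\|\nabla g\|_{X_0}\lesssim\|g\|_\sigma/\rho,\qquad
\|d\nabla g\|_{\ell^1\to X_0}\lesssim W^2\|g\|_\sigma/\rho^2 .
\]
\end{lem}
\begin{proof}
Powers of the degree are absorbed by the loss $\tau$ in $\sigma$. The near estimates in (i) follow by
differentiating the monomials. For $a\in\A$, \eqref{nA} gives
\begin{equation}\label{farco}
|f_{kl}(\bar a,\alpha)|\le|f|_{kld}\,\frac{r_a}{\rho\,r^\alpha}.
\end{equation}
Since $k$ and $\alpha$ leave at most two choices for $a$, (i) follows.

For near $n$, (ii) follows from (i) and $R_n\le C\theta^{-1}\av n^{-s}$. For a far component with index
$n$, conservation of momentum leaves two possibilities in \eqref{farco}. If $N|k|\ge|n|/2$, then
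$r_n\le r(2N|k|/|n|)^s\le\theta^{-1}(2|k|/|n|)^s$. Otherwise some entry $a'$ of $\alpha$ has modulus at
least $|n|/(2d)$. Its index is determined up to sign by $n$, $k$ and the other entries, and
$r_n|z_{a'}|/r_{a'}\le W(2d/|n|)^s\|z\|_E$. Summation over the other entries gives (ii).

For far $n$, the coefficient of a monomial $J^l\prod I_j^{m_j}$ in $\partial_{I_n}g$ is that in
$\partial_n\partial_{\bar n}g$, divided by $m_n+1$. This divisor differs from $1$ for at most $d$ values
of $n$. So \eqref{nB}, together with the $2N+1$ near components, gives the first bound in (iii) on the
complex set $|J_n|\le\rho$, $\sum_{\rm far}|I_n|^{1/2}/r_n\le1/2$. The second one follows from Cauchy's
estimate in each $I_n$ separately, on discs of radius $\rho/(16W^2)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
We now run the iteration. A subscript $\nu$ refers to the scale $r_\nu$, where $r_0$ is small and
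$r_{\nu+1}=r_\nu^{1.001}$; the far radii of Section \ref{sec:norms} will not appear again. Let
$\sigma_\nu=\sigma_0(1+2^{-\nu})/2$ and $\tau_\nu=(\sigma_\nu-\sigma_{\nu+1})/100$. The constant
$\sigma_0$ is chosen first. Then $r_0$ is taken so small that $\tau_\nu^{-s-4}\le M_\nu$ for all $\nu$,
and $\varepsilon$ is chosen last.

We shall declare certain cells of scale $r_\nu$ to be \emph{admissible}, each lying in an admissible cell
of the preceding scale. An admissible cell carries a real Hamiltonian
\[
H_\nu=h_\nu+f_\nu,\qquad h_\nu=H_{\rm NLS}+g_0+\dots+g_\nu,\qquad \av{f_\nu}=0,\quad \av{g_j}=g_j,
\]
which depends only on the cell and satisfies
\begin{equation}\label{ind}
\|f_\nu\|_{\sigma_\nu}\le r_\nu^{4.1},\qquad\|g_\nu\|_{\sigma_\nu}\le r_\nu^{4.18},\qquad
\|h_\nu^{(2)}\|_{\sigma_\nu}\le M_\nu^{C_1}r_\nu^4 .
\end{equation}
Here $C_1$ is a large absolute constant.

\medskip
\noindent{\em Start of the iteration.}
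Let $\Omega_n=\tilde\omega_n-4\sum_jI_j$. By Theorem \ref{thmA} and the compactness of $Q$ there is
$t>0$ such that on the complex $\ell^1$ neighbourhood of radius $t$ of each $\T_\xi$, $\xi\in Q$, the
functions $P$, $\Omega$ and $(\partial_n\partial_{\overline{n+m}}P)_n$ are holomorphic and uniformly
bounded in $\C$, $\ell^1$ and $X_m$, respectively. Consider the points such that, for each near $n$,
$|J_n|\le4\rho_0$ and one of $|z_n|,|\bar z_n|$ equals $e^{2\sigma_0}R_n$, while
$\sum_{a\in\A}|z_a|\le t/2$. They lie in such a neighbourhood if $\sigma_0$ and $r_0$ are small. Cauchy's
estimates thus show that $\|P\|_{\sigma_0}<\infty$ on each of the finitely many cells of scale $r_0$. We
call all these cells admissible and put $g_0=\varepsilon\av P$, $f_0=\varepsilon(P-\av P)$. The first two
bounds in \eqref{ind} hold for small $\varepsilon$.

On the set $|J_n|\le N_0^{-3}$, $\sum_{a\in\A}|z_a|\le t/2$, the function $H^{(2)}_{\rm NLS}$ is bounded,
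and
\[
\partial_n\partial_{\overline{n+m}}H^{(2)}_{\rm NLS}
=\delta_{m0}\big(\omega_n-\omega_n(\zeta)\big)+\bar z_nz_{n+m}\,\partial_{I_{n+m}}\omega_n
\]
is bounded in $X_m$. In its terms $2|l|+d\ge4$, and $r^\alpha w(\alpha)^2\le r_0^d$ because the indices
occur in pairs. Cauchy's estimates give the third bound in \eqref{ind}.

\medskip
\noindent{\em Small divisors.}
Let $\cC$ be an admissible cell of scale $r_\nu$ and $\omega^\nu=\nabla h_\nu$. We omit the subscript
$\nu$ from $r,\theta,N$, etc. Since $W_j^2r_j^{0.18}=r_j^{0.03}$, Lemma \ref{fields} (iii) and
\eqref{ind} yield
\begin{equation}\label{twistclose}
\|\omega^\nu-\omega\|_{X_0}+\|d\omega^\nu-d\omega\|_{\ell^1\to X_0}\le r_0^{0.01}
\qquad\text{on }\widehat\cC .
\end{equation}

\begin{lem}\label{prob}
Let $\kappa=k+\kappa'$, where $k\ne0$ is supported on near modes, $|\sum k_n|\le\sqrt N$, and $\kappa'$
is supported on far modes with $|\kappa'|\le4$. Then
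\[
\mathbb P\big(|\kappa\cdot\omega^\nu(\xi)|\le2\eta|\kappa|\ \big|\ \cC\big)\lesssim\theta^{0.1}.
\]
\end{lem}
\begin{proof}
Let $T=-d\Omega$. By Corollary \ref{corB} (ii) there is a vector $v$, supported on the near modes, with
\[
\|v\|_{\ell^\infty}\le C,\qquad\sum v_n=0,\qquad v\cdot T(\zeta)\kappa\ge|k|/2 .
\]
By Theorem \ref{thmA} and Cauchy's estimate, $\|T(\xi)-T(\zeta)\|_{\ell^1\to\ell^1}\le CNr$ for
$\xi\in\cC$. The matrix $d\omega^\nu$ is symmetric, and $v$ annihilates constant sequences. So by
\eqref{twistclose} the derivative of $\kappa\cdot\omega^\nu$ in the direction $v$ is at most $-|k|/4$
throughout $\cC$. As $|\kappa|\le5|k|$, the set in question meets each line $\xi+tv$ in a $t$-interval of
length at most $C\eta$. By Fubini's theorem and \eqref{sides}, its relative measure is at most
$C\eta\sum_n|v_n|/(\rho\theta^{1.8})\le CN\theta^{0.1}$.
\end{proof}

Call a monomial \emph{relevant} if its far degree is at most $3$, or if its far degree is $4$ and one of
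its far indices has modulus less than $M'$. Given a subcell $\cC'$ of scale $r'$, call a near harmonic
$k$ \emph{bad} if some relevant monomial with near harmonic $k$ and harmonic $\kappa\ne0$, where
$\sum\kappa_n=\sum n\kappa_n=0$, satisfies $|\kappa\cdot\omega^\nu(\zeta')|<\eta$.

\begin{lem}\label{bad}
The harmonic $k=0$ is never bad. For $k\ne0$ one has
$\mathbb P(k\text{ is bad}\mid\cC)\lesssim|k|^8\theta^{0.1}$.
\end{lem}
\begin{proof}
If $k=0$, the monomial is $z_a\bar z_bz_{a'}\bar z_{b'}$ with far indices and $a+a'=b+b'$. Its energy
$2(a-b)(a-b')$ is not zero, because $\kappa\ne0$. The set $\Omega(Q)$ is compact in $\ell^1$. So for small
$r_0$, \eqref{twistclose} shows that on the far modes $\omega_n^\nu-4\pi^2n^2$ differs from a constant by
at most $1$. Hence $|\kappa\cdot\omega^\nu(\zeta')|\ge8\pi^2-4$.

Let $k\ne0$. The inequality $|\kappa\cdot\omega^\nu(\zeta')|<\eta$ forces $|\ee(\kappa)|\le C|k|$. Cancel
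the far factors $z_n\bar z_n$. If four far factors remain, set aside one with index of modulus less than
$M'$. At most three are then left, and their indices satisfy
\[
\sum\pm n_j=a,\qquad\sum\pm n_j^2=b,\qquad|a|,|b|\le L:=C(M')^2|k| .
\]
We claim that $|n_j|\le CL^2$. This is clear if all signs agree. Otherwise, up to an overall sign,
\[
(n_1-n_2)(n_1+n_2)=b\qquad\text{or}\qquad2(n_1-a)(n_2-a)=a^2-b,
\]
for the signs $+-$ and $++-$, respectively. The factors $n_1-n_2$ in the first case, and $n_1-a$,
$n_2-a$ in the second, are nonzero integers since no pair is left. This proves the claim.

Thus $\kappa$ belongs to a set, depending only on $k$, with $\lesssim|k|^8$ elements. For $\xi\in\cC'$ we
have
\[
\|\omega^\nu(\xi)-\omega^\nu(\zeta')\|_{\ell^\infty}\le C\|\xi-\zeta'\|_{\ell^1}\le CN'\rho\theta^2\le\eta .
\]
Since $|\sum k_n|\le4$, Lemma \ref{prob} applies to each such $\kappa$.
\end{proof}

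\begin{prop}\label{step}
Outside a set of conditional probability $\theta^{0.04}$, the subcells $\cC'$ of an admissible cell
$\cC$ can be declared admissible. On each of them $H_{\nu+1}=H_\nu\circ\Theta_\nu$, where $\Theta_\nu$ is
the time-one flow of a real Hamiltonian $\chi_\nu$ with
\begin{equation}\label{chi}
\|\chi_\nu\|^{\sharp\,\prime}_{\sigma_\nu-70\tau_\nu}\lesssim\rho'\,r^{0.1}\theta^{-4.9}.
\end{equation}
The map $\Theta_\nu$ sends $D_{\nu+1}:=D'(\sigma_{\nu+1})$ into $D_\nu$, and the identity
$H_{\nu+1}=H_\nu\circ\Theta_\nu$ holds on $D_{\nu+1}\cap E$.
\end{prop}
\begin{proof}
Write $f=f_\nu$, $h=h_\nu$, $\sigma=\sigma_\nu$ and $\tau=\tau_\nu$. Let $f^{\rm bad}$ be the sum of all
terms of $f$ with a bad near harmonic. The coefficients of $f$ are the same for all subcells $\cC'$. By
Lemma \ref{bad} and $|k|^8e^{-p\tau|k|}\lesssim1$,
\[
\mathbb E\big(\|f^{\rm bad}\|_{\sigma-\tau}^p\ \big|\ \cC\big)\lesssim\theta^{0.1}\|f\|_\sigma^p .
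\]
By Markov's inequality, outside a set of conditional probability $\theta^{0.04}$,
\begin{equation}\label{markov}
\|f^{\rm bad}\|_{\sigma-\tau}\le\theta^{0.05/p}\|f\|_\sigma=\theta^{10}\|f\|_\sigma .
\end{equation}
The subcells satisfying \eqref{markov} will be the admissible ones. Fix one of them and write
\[
f-f^{\rm bad}=f^{\ge5}+f^{\rm far}+f^{\rm good},
\]
where $f^{\ge5}$ has far degree at least $5$, $f^{\rm far}$ is as in Lemma \ref{restrict} (ii), and
$f^{\rm good}$ consists of relevant monomials. From now on all norms are taken on $\cC'$. We suppress
their index, which starts at $\sigma-\tau$ and decreases by $\tau$ at each use of Lemma \ref{bracket}. By
Lemma \ref{restrict} and \eqref{markov},
\begin{equation}\label{pieces}
\|f^{\rm bad}+f^{\ge5}+f^{\rm far}\|\lesssim\theta^{4.15}r^{4.1},\qquad
\|f\|+\|f^{\rm good}\|\lesssim\theta^{-1}r^{4.1}.
\end{equation}
Lemma \ref{restrict} (iii) gives $\|h^{(2)}\|\le CM^{C_2}M^{C_1}(r')^4$, where $C_2$ does not depend on
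$C_1$. As $M'=M^{1.001}$, this is at most $\frac12(M')^{C_1}(r')^4$ if $C_1$ is large enough.

All harmonics of $f^{\rm good}$ satisfy $|\kappa\cdot\omega^\nu(\zeta')|\ge\eta$, and taking the bracket
with $h^{(2)}$ creates no new harmonics. So Lemma \ref{homol} allows us to define
$\chi^0,\dots,\chi^{59}$ by
\[
\{\chi^0,\omega^\nu(\zeta')\cdot I\}=f^{\rm good},\qquad
\{\chi^{j+1},\omega^\nu(\zeta')\cdot I\}=\{h^{(2)},\chi^j\}.
\]
Since $\rho'/\eta=\theta^{0.1}$, Lemma \ref{bracket} gives
$\|\chi^j\|^\sharp\lesssim\theta^{0.1j}\eta^{-1}\|f^{\rm good}\|$. Hence $\chi_\nu=\chi=\sum_j\chi^j$
satisfies \eqref{chi}, and
\[
G:=\{h,\chi\}=-f^{\rm good}+f^{\rm rem},\qquad f^{\rm rem}=\{h^{(2)},\chi^{59}\},\qquad
\|f^{\rm rem}\|\lesssim\theta^5r^{4.1}.
\]
By \eqref{chi} and Lemma \ref{fields}, the flow of $\chi$ exists on $D_{\nu+1}$ for complex times
$|t|\le r^{-0.05}$, with values in $D'(\sigma_{\nu+1}+\tau)\subseteq D_\nu$. It preserves $E$.

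Let $\mathcal L=\{\cdot,\chi\}$. Apply Lemma \ref{bracket} $j$ times with $\tau_1=\tau/j$ and
$\tau_2=\tau$. This gives
$\|\mathcal L^jf\|\le(Cj\|\chi\|^\sharp/(\rho'\tau^2))^j\|f\|$, and likewise for $G$. The Lie series
therefore converges, and
\[
H_\nu\circ\Theta_\nu=h+\big(f^{\rm bad}+f^{\ge5}+f^{\rm far}+f^{\rm rem}\big)+q,\qquad
q=\sum_{j\ge1}\mathcal L^j\Big(\frac f{j!}+\frac G{(j+1)!}\Big),
\]
with $\|q\|\lesssim\theta^{-6}r^{4.2}=r^{4.194}$. The four terms in parentheses have zero average. We put
\[
g_{\nu+1}=\av q,\qquad f_{\nu+1}=f^{\rm bad}+f^{\ge5}+f^{\rm far}+f^{\rm rem}+q-\av q .
\]
Since $(r')^{4.1}=\theta^{4.1}r^{4.1}$ and $(r')^{4.18}=r^{4.18418}$, the bounds \eqref{ind} hold for
$\nu+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q'$ be the set of those $\xi$ whose cells are admissible at all scales. For small $r_0$,
$\mathbb P(Q')\ge1-\sum\theta_\nu^{0.04}\ge1-\delta$. Fix $\xi\in Q'$ and let
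\[
\Theta^\nu=\Theta_0\circ\dots\circ\Theta_{\nu-1}:D_\nu\to D_0 .
\]
These maps are holomorphic, symplectic and uniformly bounded in $\ell^1$.

Let $z\in\T_\xi$. Compose $\Theta^\nu$ with the flow of $\chi_\nu$ starting at $z$, and apply Cauchy's
estimate on the disc $|t|\le r_\nu^{-0.05}$. We obtain
$\|\Theta^{\nu+1}(z)-\Theta^\nu(z)\|_{\ell^1}\le Cr_\nu^{0.05}$. So $\Theta^\nu$ converges in $\ell^1$,
uniformly on $\T_\xi$, to a map $\Theta$. By Lemma \ref{fields} (ii) and \eqref{chi},
\[
\|\Theta_j(z)-z\|_E\le r_j^{0.01}(1+\|z\|_E)\qquad\text{on }D_{j+1}\cap E .
\]
Consequently $\|\Theta^\nu(z)-z\|_E\le Cr_0^{0.01}$ on $\T_\xi$ for all $\nu$. This proves the first
bound in (i). It also shows that the convergence takes place in $h^{s-1}$.

By Lemma \ref{fields} (iii), $\omega^\nu(\xi)$ converges to a limit $\omega^\varepsilon$, with
\begin{equation}\label{freq}
\|\omega^\varepsilon-\omega^\nu(\xi)\|_{\ell^\infty}\le r_\nu^{2.1}.
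\end{equation}
Together with \eqref{twistclose} this gives the second bound in (i). Fix a finitely supported integer
vector $\kappa\ne0$. For all large $\nu$ it satisfies the assumptions of Lemma \ref{prob}. If
$\kappa\cdot\omega^\varepsilon=0$, then $|\kappa\cdot\omega^\nu(\xi)|\le\eta_\nu|\kappa|$ by
\eqref{freq}, and the probability of this event tends to $0$. Removing countably many null sets from
$Q'$, we obtain $Q_\varepsilon$ and (ii).

To prove (iii), let $z(t)=(e^{-it\omega_n^\varepsilon}z_n)_n$ and $y_\nu(t)=\Theta^\nu(z(t))$. As
$H\circ\Theta^\nu=H_\nu$ on $D_\nu\cap E$ and $\Theta^\nu$ is symplectic, we have the identity in $\ell^1$
\[
\dot y_\nu-V_H(y_\nu)=d\Theta^\nu\big(\dot z-V_{H_\nu}(z)\big).
\]
By \eqref{freq} and Lemma \ref{fields} (i), the vector in parentheses has norm $\lesssim r_\nu^{2.1}$. By
Cauchy's estimate, $\|d\Theta^\nu\|_{\ell^1\to\ell^1}\le Cr_\nu^{-2}$ on $\T_\xi$. So the right-hand side
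tends to $0$ uniformly in $t$. Since $V_H:h^3\to h^1$ is continuous, $\Theta(z(t))$ is an integral curve
of $V_H$. This is (iii).

Finally suppose that $\Theta(e^{i\phi}z)=\Theta(z)$ for some $z\in\T_\xi$. By uniqueness of $H^1$
solutions of \eqref{eq} the same holds along the orbit $z(t)$, which is dense in $\T_\xi$ by (ii). Hence
$\Theta(e^{ij\phi}z)=\Theta(z)$ for all $j\in\Z$. By (i), $|e^{ij\phi_n}-1|\le2\delta<1$ for all $j$ and
$n$, so $e^{i\phi_n}=1$. Thus $\Theta$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The map $\Phi^{-1}\circ\Theta$ is a homeomorphism from $\T_\xi$ onto a compact subset of $H^{s-1}$, and
it conjugates a minimal rotation of $\T_\xi$ to the flow. This gives the first two claims. By (B2),
$(\Phi^{-1}-\mathcal F^{-1})\Theta(\T_\xi)$ is compact in $H^s$. Therefore
$\hat u(t,n)=\Theta(z(t))_n+o(|n|^{-s})$ uniformly in $t$, and Theorem \ref{main} (i) applies.
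\end{proof}

\section{Appendix A: Asymptotic estimates of the Birkhoff map}
In this appendix we verify the condition on diagonals for $P$. The estimates must be uniform in all the
other Fourier indices, so they do not follow from (B2). We derive them from the fact that $\Phi$
conjugates the NLS flow to a rotation.

\begin{lem}\label{phases}
Let $\Sigma$ be a real analytic map of $\ell^2$ which preserves the actions and commutes with rotations.
Then $\Sigma(z)_n=e^{i\psi_n(z)}z_n$ with real analytic, rotation invariant functions $\psi_n$. Each torus
$\T_\xi$ has a complex $\ell^2$ neighbourhood on which $\psi-\psi|_{\T_\xi}$ is a bounded holomorphic
function with values in $\ell^\infty$.
\end{lem}
\begin{proof}
By equivariance, the holomorphic extension of $\Sigma_n$ is divisible by $z_n$. By the maximum principle
in the variable $z_n$, the quotients are bounded near the compact set $\T_\xi$, uniformly in $n$. They
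have modulus one at real points and are constant on $\T_\xi$. By Cauchy's estimate they have logarithms
on a smaller neighbourhood which does not depend on $n$.
\end{proof}

We use this lemma three times. First, translations and phase rotations of $u$ are symplectic and preserve
the actions, so they commute with rotations. They are periodic in the group parameter. By continuity and
$d_0\Phi=\mathcal F$, they act by $z_n\mapsto e^{2\pi inx}z_n$ and $z_n\mapsto e^{i\phi}z_n$. In
particular $P$ contains only harmonics with $\sum\kappa_n=\sum n\kappa_n=0$. We also recall that
$\mu:=\int_0^1|u|^2dx=\sum I_n$, see \cite{GK}.

Second, the time-one map of the NLS flow is real analytic on $L^2$ by \cite{Bo1}. Together with (B3), the
lemma shows that $\tilde\omega$ extends to a bounded holomorphic $\ell^\infty$-valued function on a
complex $\ell^2$ neighbourhood of each torus.

Third, the involution $(\iota u)(x)=\overline{u(-x)}$ is antisymplectic and preserves the periodic
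spectrum. So $\Sigma(z)=\overline{\Phi\iota\Phi^{-1}(z)}$ is symplectic and of the form $e^{i\psi}z$,
with $\psi(0)=0$. By (B2), $\Sigma-{\rm id}$ is analytic from $h^1$ to $h^2$. The maximum principle then
gives $\psi_n=O(1/n)$, locally uniformly on a complex neighbourhood of $h^1$. As $\Sigma$ is symplectic,
$\sum dI_n\wedge d\psi_n=0$, so $z\mapsto e^{i\psi/2}z$ is symplectic as well. We compose $\Phi$ with this
map. Then (B1)--(B3) remain true, and in addition
\begin{equation}\label{reverse}
\Phi(\iota u)=\overline{\Phi(u)} .
\end{equation}
This is the normalization used in the paper.

\begin{thm}\label{thmA}
Each torus $\T_\xi$, $\xi\in Q$, has a complex $\ell^1$ neighbourhood on which $P$,
$\Omega=(\tilde\omega_n-4\mu)_n$ and $(\partial_n\partial_{\overline{n+m}}P)_n$ are bounded holomorphic
functions with values in $\C$, $\ell^1$ and $X_m$, respectively. The last bound is uniform in $m\in\Z$.
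\end{thm}

Let $U=\Phi^{-1}(z)$, with Fourier coefficients $\hat U_n(z)$, and let $g_n=\partial_n\hat U_n$. By (B2),
$g_n=1+O(1/n)$ on $\T_\xi$. Choose $t_0>0$ such that on the complex $\ell^2$ neighbourhood of $\T_\xi$ of
radius $t_0$ the maps $U$ and $\tilde\omega$ are bounded and holomorphic, and $|g_n-1|\le1/2$ for all
large $|n|$. Then choose a finite set $S$ which contains the remaining indices and satisfies
$\sum_{n\notin S}\sqrt{\xi_n}\le c_0t_0$. Here $c_0$ is a small absolute constant.

We work on rotation invariant sets $\mathcal U$ on which the variables with $n\in S$ range over a small
complex neighbourhood of their torus, and $\sum_{n\notin S}(|z_n|+|\bar z_n|)<t$. Initially $t=t_0/2$.
We shall shrink $\mathcal U$ finitely many times, each time dividing $t$ by an absolute constant. Thus
$\mathcal U$ remains a neighbourhood of $\T_\xi$.

For a sequence space $X$, let $\cO[X]$ be the class of bounded holomorphic $X$-valued functions on such a
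set. We write $\cO$ for the scalar class, and $O_X$ for an element of $\cO[X]$. Sequences are indexed by
$n\notin S$ and extended by zero. Expand as in \eqref{series}, with $S$ as the set of near modes, centre
$\xi$, and no restriction on the harmonics. By Cauchy's estimates, membership in $\cO[X]$ is equivalent,
up to shrinking, to bounds
\begin{equation}\label{coef}
\|f_{kl}(\alpha)\|_X\prod_{n\in S}\xi_n^{|k_n|/2}\le Ce^{-|k|/C}C^{|l|}\,d!\,t^{-d}.
\end{equation}
So $\cO[X]$ is mapped into $\cO[Y]$ if we apply to each coefficient an operator $X\to Y$ whose norm is
bounded by a fixed power of the degree. Let $D_n$ be the operator which multiplies a monomial by
$\kappa_n$. Then $\tilde\omega\cdot D$ preserves $\cO[X]$.

\begin{lem}\label{division}
Let $\varphi\in\cO[\ell^\infty]$ contain only harmonics with $\sum\kappa_n=0$. If $\omega\cdot D\varphi$,
computed termwise, belongs to $\cO[\ell^1]$, then so does $\varphi-\av\varphi$.
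\end{lem}
\begin{proof}
Write $\varphi=\sum z^{[\kappa]}\varphi_\kappa(I)$. Let $\mathcal P$ be the set of complex actions with
$|I_n-\xi_n|<a$ for $n\in S$ and $\sum_{n\notin S}|I_n|^{1/2}<t$. Up to shrinking, \eqref{coef} is
equivalent to a bound on $\sup_{\mathcal U}|z^{[\kappa]}|\,\sup_{\mathcal P}\|\varphi_\kappa\|_X$ that is
uniform in $\kappa$. Indeed, after a slight enlargement of $\mathcal U$, one can prescribe $I$ together
with a lower bound for the one of $|z_n|,|\bar z_n|$ that occurs in $z^{[\kappa]}$. Let $\mathcal P'$ be
obtained from $\mathcal P$ by dividing $a$ and $t$ by $10$. It suffices to show that for $\kappa\ne0$ and
$G=\kappa\cdot\omega(I)$,
\[
\sup_{\mathcal P'}\|\varphi_\kappa\|_{\ell^1}\le C|\kappa|^2\sup_{\mathcal P}\|G\varphi_\kappa\|_{\ell^1}.
\]
We have $|G-4\pi^2\ee(\kappa)|\le C|\kappa|$, so we may assume that $|G|\le B:=C|\kappa|$ on
$\mathcal P$. By Corollary \ref{corB} (i), some first derivative of $G$ at the centre of $\mathcal P$ has
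modulus at least $c$. Hence $|G(I^0)|\ge c$ for some $I^0\in\mathcal P'$.

Given $I\in\mathcal P'$, the disc $I+\lambda(I^0-I)$, $|\lambda|\le2$, lies in $\mathcal P$. On it
$\log(B/|G|)$ is nonnegative and superharmonic. By the Poisson formula at $\lambda=1$, its mean over
$|\lambda|=2$ is at most $3\log(B/c)$. The claim follows from the subharmonicity of
$\log\|\varphi_\kappa\|_{\ell^1}$, applied first to finitely many components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The functions $\hat U_j$ are uniformly bounded, and $\hat U_j$ contains only monomials of momentum $j$. By
\eqref{coef}, $u:=\sum_j\hat U_j=U|_{x=0}$ belongs to $\cO$. The same holds for its conjugate $\bar u$,
and \eqref{reverse} says that $\bar u(z,\bar z)=u(\bar z,z)$. We use $\ee$ and $\mm$ also for the
operators which multiply a monomial by its energy and its momentum, and $\Pi$ for the projection onto
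momentum $0$. In these terms the NLS equation is the identity of series
\begin{equation}\label{nlsid}
4\pi^2(\ee-\mm^2)u=2u^2\bar u-\tilde\omega\cdot Du .
\end{equation}
The right-hand side is in $\cO$, and its first and second derivatives are bounded uniformly in their
indices.

\smallskip
{\em Step 1: first derivatives.}
Differentiation of \eqref{nlsid} by $\partial_{\bar n}$ replaces $\ee-\mm^2$ by $\ee-n^2-(\mm-n)^2$. The
sum over $n$ of $\av{\ee-n^2-(\mm-n)^2}^{-1}$ is bounded uniformly in $\ee,\mm$. Hence
\begin{equation}\label{anti}
\partial_{\bar n}u=O_{\ell^1},\qquad\partial_n\bar u=O_{\ell^1}.
\end{equation}
For $v_n=\partial_nu$ the multiplier is $s_n=4\pi^2(\ee-\mm^2-2n\mm)$. On monomials with $\mm\ne0$ let
\[
K_n=-\frac1{8\pi^2\mm}\,b\Big(n-\frac{\ee-\mm^2}{2\mm}\Big),
\]
with $b$ as in \eqref{bdef}. Then $K_n=1/s_n$ except for at most three values of $n$, where $K_n=0$, and
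$\|K\|_{\ell^2}+\|K\|_{BV}\le C/|\mm|$. Since $\Pi v_n=g_n$, it follows that
\[
v_n=g_n(1+\varphi_n),\qquad\Pi\varphi_n=0,\qquad\varphi_n=O_{\ell^2}.
\]
Note that $\partial_n\tilde\omega=\bar z_n\partial_{I_n}\tilde\omega$ and $(\bar z_n)_n\in\ell^1$. We
differentiate \eqref{nlsid} by $\partial_n$, divide by $g_n$ and use \eqref{anti}. With
$Y=4(u\bar u-\mu)$, so that $\Pi Y=0$, this gives
\begin{equation}\label{ric}
s_n\varphi_n+\tilde\omega\cdot D\varphi_n+q_n(1+\varphi_n)=Y(1+\varphi_n)+O_{\ell^1},\qquad
q_n:=\omega\cdot D\log g_n+\Omega_n .
\end{equation}
Applying $\Pi$ we find $q_n=\Pi(Y\varphi_n)+O_{\ell^1}=O_{\ell^2}$. Thus $s_n\varphi_n=Y+O_{\ell^2}$, and
as $\ell^2\cdot\ell^2\subseteq\ell^1$,
\begin{equation}\label{phi}
\varphi_n=K_nY+O_{\ell^1},\qquad q_n=\Pi(Y\,K_nY)+O_{\ell^1}.
\end{equation}

\smallskip
{\em Step 2: the function $g_n$.}
Take two monomials of $Y$ with momenta $\mm,-\mm$, energies $\ee,\ee'$ and multipliers $K_n,K'_n$. Except
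for at most six values of $n$,
\[
K_n+K_n'=4\pi^2(\ee+\ee'-2\mm^2)K_nK_n',
\]
and $\mm^2KK'$ is bounded in $\ell^1$. Symmetrizing in \eqref{phi}, we obtain
\[
q_n=2\pi^2\,\ee\,\Pi\big((K_nY)^2\big)+O_{\ell^1}=\omega\cdot Da_n+O_{\ell^1},\qquad
a_n=\tfrac12\Pi\big((K_nY)^2\big)=O_{\ell^1}.
\]
Therefore $\omega\cdot D(\log g_n-a_n)+\Omega_n=O_{\ell^1}$. Taking the average shows that
$\Omega\in\cO[\ell^1]$. Lemma \ref{division} then gives $\log g_n=\av{\log g_n}+O_{\ell^1}$.

Let $\bar v_n=\partial_{\bar n}\bar u$ and $\bar g_n=\Pi\bar v_n$. As $\Phi$ is symplectic,
$\Pi(v_n\bar v_n-\partial_n\bar u\,\partial_{\bar n}u)=1$. Hence $g_n\bar g_n=1+O_{\ell^1}$. By
\eqref{reverse}, $\av{\log g_n}=\av{\log\bar g_n}$. We conclude that $g_n=1+O_{\ell^1}$, and so
\[
v_n=1+K_nY+O_{\ell^1},\qquad\bar v_n=1+\bar K_nY+O_{\ell^1}.
\]
Here $\bar K_n$ is obtained from $K_n$ by changing the signs of $\ee$ and $\mm$. One checks that
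$\bar K_n=-K_{n-\mm}$, whence $\|K+\bar K\|_{\ell^1}\le|\mm|\,\|K\|_{BV}\le C$. Thus
\begin{equation}\label{first}
v_n,\ \bar v_n=O_{BV},\qquad v_n,\ \bar v_n=1+O_{\ell^2},\qquad v_n\bar v_n=1+O_{\ell^1}.
\end{equation}

\smallskip
{\em Step 3: second derivatives.}
Let $y_n=\partial_n\partial_{\overline{n+m}}u$ with $m\ne0$. The multiplier of $y_n$ in the
differentiated identity \eqref{nlsid} is affine in $n$, with slope $-8\pi^2m$. So $y_n=O_{\ell^2}$, and
similarly for $\partial_n\partial_{\overline{n+m}}\bar u$. By \eqref{anti} and \eqref{first}, the
differentiated right-hand side then equals $4u+O_{\ell^2}$. Dividing by the multiplier as in Step 1, we
get $y_n=O_{BV}$, uniformly in $m$.

For $m=0$ we use symplecticity once more. Write $\mathbf U=(U,\bar U)$, indicate derivatives by
subscripts, and let $\mathsf B$ be the bilinear form $\int_0^1(U_1\bar U_2-\bar U_1U_2)\,dx$. For every
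symbol $a$, the function $\mathsf B(\mathbf U_{\bar n},\mathbf U_a)$ is constant. Hence
\[
\beta_{na}:=\mathsf B(\mathbf U_{n\bar n},\mathbf U_a)=-\mathsf B(\mathbf U_{\bar n},\mathbf U_{na}).
\]
The last expression is the projection of
$\bar v_n\,\partial_av_n-\partial_{\bar n}u\,\partial_a\partial_n\bar u$ onto the momentum opposite to
that of $z_a$. By \eqref{anti} and \eqref{first} it equals $\partial_ag_n+O_{\ell^1}=O_{\ell^1}$,
uniformly in $a$. A given monomial can occur in $\beta_{na}$ for at most two symbols $a$. So by
\eqref{coef}, $\sum_a\|(\beta_{na})_n\|_{\ell^1}$ is bounded. Expanding $\mathbf U_{n\bar n}$ in the
symplectic basis $(\mathbf U_a)$, we find
\[
\partial_n\partial_{\bar n}u=\sum_a\pm\beta_{n\bar a}\,\partial_au=O_{\ell^1}.
\]

\smallskip
{\em Step 4: conclusion.}
The function $G=F(u\bar u)$ is bounded and holomorphic on a small complex $\ell^1$ neighbourhood of
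$\T_\xi$. By the chain rule,
\[
\partial_n\partial_{\overline{n+m}}G=G_{u\bar u}\,v_n\bar v_{n+m}
+G_u\,\partial_n\partial_{\overline{n+m}}u+G_{\bar u}\,\partial_n\partial_{\overline{n+m}}\bar u+\dots,
\]
where each omitted term contains a factor from \eqref{anti}. By \eqref{first} and Step 3 this sequence is
bounded in $X_m$, uniformly in $m$. The finitely many entries with an index in $S$ are bounded by
Cauchy's estimate. Finally, $P$ is the average of $G$ over the translations
$z_n\mapsto e^{2\pi inx}z_n$, and these multiply an $m$-diagonal by a phase independent of $n$.
\end{proof}

\section{Appendix B: The Hessian of the NLS Hamiltonian}
In this appendix we prove the nondegeneracy of the matrix $T=-d\Omega$, with entries
$T_{mn}=4-\partial_{I_m}\omega_n$. We consider finitely supported actions $I$ with
$\sum\av n^2I_n\le C_0$, and all constants depend only on $C_0$. The corresponding potentials form a
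relatively compact subset of $L^2$. By the discussion after Lemma \ref{phases}, the entries of $T$ are
continuous and uniformly bounded.

Let $\Lambda$ be the support of $I$ and $\Delta(\lambda)$ the discriminant of $L(u)$. Let $G_n$ be the
spectral gap belonging to $I_n$, and $\lambda_n$ the zero of $\Delta'$ in $G_n$. On the gaps put
$\mathsf v=\operatorname{arccosh}(|\Delta|/2)$. We use the following standard facts; see \cite{GK},
\cite{Ko}. The actions are $I_n=\frac2\pi\int_{G_n}\mathsf v$. The quasimomentum
\[
\mathsf p(\lambda)=\lambda+\frac1\pi\sum_{n\in\Lambda}\int_{G_n}\frac{\mathsf v(t)\,dt}{t-\lambda}
=\lambda-\frac\mu{2\lambda}-\frac{\rm const}{\lambda^2}-\frac{H_{\rm NLS}}{8\lambda^3}+\dots
\]
satisfies $\Delta=2\cos\mathsf p$. Moreover, uniformly on compact subsets of $L^2$,
\begin{equation}\label{std}
\operatorname{dist}(G_m,G_n)\ge c|m-n|,\qquad|\Delta''(\lambda_n)|\ge c,\qquad
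\Delta(\lambda_n)^2-4\le C|G_n|^2\le CI_n .
\end{equation}
For $m,n\in\Lambda$ define
\[
A_{mn}=\frac1\pi\int_{G_m}\frac{\mathsf v'(t)\,dt}{\lambda_n-t}.
\]
For $m\ne n$, integration by parts gives
\begin{equation}\label{Aoff}
0\le-A_{mn}=\frac1\pi\int_{G_m}\frac{\mathsf v(t)\,dt}{(t-\lambda_n)^2}\le\frac{CI_m}{(m-n)^2}.
\end{equation}

\begin{lem}\label{hess}
The columns of $A$ sum to $1$, and the $\Lambda\times\Lambda$ block $T_\Lambda$ of $T$ satisfies
\[
A^tT_\Lambda A=\operatorname{diag}(d_n),\qquad c\le d_n\le C .
\]
In particular, $T_\Lambda^{-1}$ has norm at most $C$ on $\ell^1(\Lambda)$ and on $\ell^\infty(\Lambda)$.
\end{lem}
\begin{proof}
Let $\delta$ be a variation of the actions in $\Lambda$. Both $\delta\mathsf p$ and $\mathsf p'$ change
sign across the gaps. So their quotient is rational. It vanishes at infinity and has at most simple poles
at the points $\lambda_n$, $n\in\Lambda$. Thus
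\[
\delta\mathsf p=-y\,\mathsf p',\qquad y=\frac12\sum_n\frac{a_n}{\lambda-\lambda_n}.
\]
Integration over the gaps gives $\delta I=Aa$, and the expansion at infinity gives
$\delta\mu=\sum a_n$. Hence $A$ is invertible and its columns sum to $1$. By \eqref{Aoff},
$1\le A_{nn}\le C$ and $A$ is bounded on $\ell^1$ and $\ell^\infty$. It is also diagonally dominant with
nonpositive entries off the diagonal, so $A^{-1}$ has nonnegative entries. In particular,
$\varrho=A^{-1}I$ satisfies $\varrho_n\ge I_n/A_{nn}$ and $\sum\varrho_n=\mu$.

Define $\mathsf q=4\lambda^2+O(1/\lambda)$ by
\[
\mathsf q'=\Big(8\lambda-4\sum_n\frac{\varrho_n}{\lambda-\lambda_n}\Big)\mathsf p' .
\]
The period of $\mathsf q'$ around $G_m$ is a multiple of $(A\varrho)_m-I_m=0$, so $\mathsf q$ is single
valued off the gaps. For a suitable constant $\hat\omega_n$, the function $\mathsf q-\hat\omega_n$ changes
sign across $G_n$, and then $(\mathsf q-\hat\omega_n)\delta\mathsf p$ is holomorphic near $G_n$. Note that
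$\frac1{2\pi i}\oint_{G_n}\delta\mathsf p\,d\lambda=-\delta I_n/2$. Integrating
$\mathsf q\,\delta\mathsf p$ over a large circle, we get $\delta H_{\rm NLS}=\sum\hat\omega_n\delta I_n$.
So $\hat\omega_n=\omega_n$.

Let $\tilde\delta$ be a second variation, with associated $\tilde a$ and $\tilde y$, and put
$Z=\delta\mathsf q+y\,\mathsf q'$. At an endpoint $e$ of $G_n$ we have $y(e)=\delta e$, so the inverse
square root singularities of the two terms of $Z$ cancel. It follows that
$(Z-\delta\omega_n)\tilde\delta\mathsf p$ is meromorphic near $G_n$, with its only pole at $\lambda_n$.
The residue is that of $-y\tilde y\,\mathsf q'\mathsf p'$. As $(\mathsf p')^2=(\Delta')^2/(4-\Delta^2)$, it
equals
\[
-\frac12d_na_n\tilde a_n,\qquad d_n=\frac{2\varrho_n\Delta''(\lambda_n)^2}{\Delta(\lambda_n)^2-4}.
\]
At infinity $Z\to4\delta\mu$. Integrating $Z\,\tilde\delta\mathsf p$ over a large circle, we obtain
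\[
\sum_n\delta\omega_n\,\tilde\delta I_n=4\,\delta\mu\,\tilde\delta\mu-\sum_nd_na_n\tilde a_n .
\]
This is the stated identity. The lower bound for $d_n$ follows from \eqref{std}. The upper bound holds
because $A$ is bounded on $\ell^1$ and $T$ has bounded entries. Finally,
$T_\Lambda^{-1}=A\operatorname{diag}(d_n^{-1})A^t$.
\end{proof}

\begin{cor}\label{corB}
(i) For every finitely supported integer vector $\kappa\ne0$ one has $\|T\kappa\|_{\ell^\infty}\ge c$.

(ii) Let $\Lambda=\{|n|\le N\}$ with $N$ large. Let $\kappa=k+\kappa'$ be an integer vector, where
$k\ne0$ is supported in $\Lambda$, $|\sum k_n|\le\sqrt N$, and $\kappa'$ is supported outside $\Lambda$
with $|\kappa'|\le4$. Then there is a vector $v$, supported in $\Lambda$, such that
$\|v\|_{\ell^\infty}\le C$, $\sum v_n=0$ and $v\cdot T\kappa\ge|k|/2$.
\end{cor}
\begin{proof}
For (i), open the gaps in the support of $\kappa$ slightly, apply Lemma \ref{hess}, and pass to the limit.

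For (ii), let $\mathbf 1=(1)_{n\in\Lambda}$ and $v=T_\Lambda^{-1}(\operatorname{sgn}k-\tau\mathbf 1)$,
where $\tau$ is determined by $\sum v_n=0$. As $A^t\mathbf 1=\mathbf 1$, we have
$\mathbf 1\cdot T_\Lambda^{-1}\mathbf 1=\sum d_n^{-1}\ge cN$. Hence $|\tau|\le C\min(1,|k|/N)$ and
$\|v\|_{\ell^\infty}\le C$.

Let $n\notin\Lambda$, and open the gap $G_n$ slightly. On $\Lambda\cup\{n\}$ we have
$A^tTv=\operatorname{diag}(d_j)A^{-1}v$. By \eqref{Aoff} and $v_n=0$, the $n$-th component of $A^{-1}v$ is
$O(I_n)$. Letting $I_n\to0$ and using \eqref{Aoff} again, we get
\[
|(Tv)_n|\le C\sum_{m\in\Lambda}\frac{I_m}{(m-n)^2}\,|(Tv)_m|\le\frac C{n^2}.
\]
Therefore $v\cdot T\kappa=|k|-\tau\sum k_n+O(N^{-2})\ge|k|/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and at extreme energies: an
elementary derivation}, Comm. Math. Phys. 157 (1993).
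\bibitem{Ar} V. I. Arnold, \emph{Proof of a theorem of A. N. Kolmogorov on the invariance of
quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys 18 (1963).
\bibitem{BG} D. Bambusi, P. G\'erard, \emph{A Nekhoroshev theorem for some perturbations of the
Benjamin--Ono equation with initial data close to finite gap tori}, arXiv:2312.02833.
\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Rational normal forms and stability of small
solutions to nonlinear Schr\"odinger equations}, Ann. PDE 6 (2020).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for
nonlinear Schr\"odinger equations}, preprint.
\bibitem{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear
Schr\"odinger equations}, arXiv:2610.26044.
\bibitem{BKM} M. Berti, T. Kappeler, R. Montalto, \emph{Large KAM tori for perturbations of the
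defocusing NLS equation}, Ast\'erisque 403 (2018).
\bibitem{BMP1} L. Biasco, J. E. Massetti, M. Procesi, \emph{Almost periodic invariant tori for the NLS on
the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021).
\bibitem{BMP2} L. Biasco, J. E. Massetti, M. Procesi, \emph{Small amplitude weak almost periodic
solutions for the 1d NLS}, Duke Math. J. 172 (2023).
\bibitem{BK} R. Bikbaev, S. Kuksin, \emph{On the parametrization of finite-gap solutions by frequency and
wavenumber vectors and a theorem of I. Krichever}, Lett. Math. Phys. 28 (1993).
\bibitem{Bo1} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and
applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{Bo2} J. Bourgain, \emph{On diffusion in high-dimensional Hamiltonian systems and PDE}, J. Anal.
Math. 80 (2000).
\bibitem{Bo3} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct.
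Anal. 229 (2005).
\bibitem{Co} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger
equation}, Math. Ann. 390 (2024).
\bibitem{EK} L. H. Eliasson, S. Kuksin, \emph{KAM for the nonlinear Schr\"odinger equation}, Ann. of
Math. 172 (2010).
\bibitem{GK} B. Gr\'ebert, T. Kappeler, \emph{The defocusing NLS equation and its normal form}, European
Mathematical Society, 2014.
\bibitem{Hu} G. Huang, \emph{Long-time stability of KdV actions near finite-gap tori under Hamiltonian
perturbations}, arXiv:2610.34601.
\bibitem{HK} G. Huang, S. Kuksin, \emph{KdV equation under periodic boundary conditions and its
perturbations}, arXiv:1309.1597.
\bibitem{KM} T. Kappeler, R. Montalto, \emph{On the stability of periodic multi-solitons of the KdV
equation}, arXiv:2009.02721.
\bibitem{KP} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{KST1} T. Kappeler, B. Schaad, P. Topalov, \emph{Asymptotics of spectral quantities of
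Zakharov--Shabat operators}, arXiv preprint, 2015.
\bibitem{KST2} T. Kappeler, B. Schaad, P. Topalov, \emph{Semi-linearity of the non-linear Fourier
transform of the defocusing NLS equation}, arXiv:1505.04455.
\bibitem{KST3} T. Kappeler, B. Schaad, P. Topalov, \emph{Scattering-like phenomena of the periodic
defocusing NLS equation}, arXiv:1505.07394.
\bibitem{Ko} E. Korotyaev, \emph{Inverse problem and estimates for periodic Zakharov--Shabat systems},
J. Reine Angew. Math. 583 (2005).
\bibitem{Ku} S. Kuksin, \emph{Analysis of Hamiltonian PDEs}, Oxford University Press, 2000.
\bibitem{KuP} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations
for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).
\bibitem{Po} J. P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear
Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002).
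\bibitem{TL} Z. Tong, Y. Li, \emph{What is the fate of full-dimensional tori with polynomial decay in
nonlinear Schr\"odinger equations?}, arXiv:2610.22072.
\end{thebibliography}

\end{document}
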